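\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{lemma}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\veps}{\varepsilon}
\newcommand{\prtl}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Growth of eigenfunctions on polygonal domains]{Power growth of $L^p$-norms of eigenfunctions on polygonal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the eigenfunctions of a planar polygon can grow like a power of the frequency in every $L^q$-norm with $q>2$. Almost every L-shaped polygon has Dirichlet eigenfunctions of arbitrarily high frequency $\lambda$ that place a fixed fraction of their mass on a set of area $\lambda^{-1/17+\veps}$. For a residual set of such polygons the area can be taken to be $\lambda^{-1/6+\veps}$, which for $2<q\le 6$ gives one third of the exponent in the spectral cluster upper bound. The $O(\lambda^\veps)$ bounds valid on rectangles and flat tori therefore fail for rational polygons, and for nonpositively curved flat surfaces with conic singularities. The eigenfunctions are carried by very thin channels of periodic orbits, and we locate them by moving a wall that the channel never meets.
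\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^2$ be a polygonal domain and let $\Delta$ be the positive Laplacian on $\Omega$ with Dirichlet boundary conditions, that is, the operator of the form $\|\nabla u\|^2$ on $H^1_0(\Omega)$. We consider its normalized eigenfunctions,
\[
\Delta\phi_j=\lambda_j^2\phi_j,\qquad \|\phi_j\|_{L^2(\Omega)}=1 .
\]

We ask how large the $L^q$-norms of the $\phi_j$ can be. Blair, Ford and Marzuola \cite{BFM} proved that Sogge's estimates for closed manifolds \cite{Sog} hold on every polygon:
\begin{equation}\label{upper}
\|\phi_j\|_{L^q(\Omega)}\lesssim\lambda_j^{\delta(q)},\qquad
\delta(q)=\begin{cases}\frac12\left(\frac12-\frac1q\right),&2\le q\le 6,\\[2pt] 2\left(\frac12-\frac1q\right)-\frac12,&6\le q\le\infty.\end{cases}
\end{equation}
They note that this exponent is sharp for spectral clusters but need not be so for single eigenfunctions, whose size matters for the construction of Gibbs measures. Where the eigenfunctions are known, they are in fact far smaller. On a rectangle they are bounded in $L^4$ \cite{Zyg}, and the divisor bound shows that they are $O(\lambda^\veps)$ in $L^\infty$. The latter bound is also conjectured for compact hyperbolic surfaces \cite{IS}. The familiar examples of power growth, such as the sphere and the disk (see \cite{Che}), rely on focusing by curvature. For non-integrable polygons the published results mostly limit concentration. Every neighborhood of the vertices carries a definite amount of mass \cite{HHM}, and in a rational polygon almost all eigenfunctions equidistribute in position \cite{MR}. We know of no published example of a polygon for which the bound $O(\lambda^\veps)$ fails.

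We show that it fails for typical members of the simplest non-integrable family, the L-shaped polygons
\[
\Omega(a,b,c,d)=\big((0,a)\times(0,b)\big)\setminus\big([c,a]\times[d,b]\big),\qquad 0<c<a,\quad 0<d<b .
\]
The words ``almost every'' and ``residual'' refer to this open set of parameters in $\RR^4$.

\begin{theorem}\label{main}
There are a set of full measure and a residual set of L-shaped polygons $\Omega$ with the following property, where $\gamma_0=\frac1{17}$ for the first set and $\gamma_0=\frac16$ for the second. For every $\gamma<\gamma_0$ there are a constant $C$, normalized Dirichlet eigenfunctions $\phi_j$ with frequencies $\lambda_j\to\infty$, and sets $\omega_j\subset\Omega$ such that
\begin{equation}\label{conc}
|\omega_j|\le\lambda_j^{-\gamma},\qquad \|\phi_j\|_{L^2(\omega_j)}\ge C^{-1}.
\end{equation}
Consequently,
\begin{equation}\label{lower}
\|\phi_j\|_{L^q(\Omega)}\ge C^{-1}\lambda_j^{\gamma\left(\frac12-\frac1q\right)}\qquad\text{for all }2<q\le\infty .
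\end{equation}
\end{theorem}

The bound \eqref{lower} follows from \eqref{conc} by H\"older's inequality. Thus the sup norms reach $\lambda^{1/34-\veps}$ on almost every L-shaped polygon, and $\lambda^{1/12-\veps}$ on a residual set. For $2<q\le6$, no improvement of \eqref{upper} valid on all polygons can lower the exponent below $\delta(q)/3$. We do not claim that $\frac1{17}$ and $\frac16$ are optimal, and the proof does not exhibit an explicit polygon.

As in \cite{BFM}, there is a companion statement for Euclidean surfaces with conic singularities. Four reflected copies of $\Omega$ glue to a closed translation surface $X_\Omega$ of genus two with one cone point, of angle $6\pi$. This surface is nonpositively curved in the sense of Alexandrov. Odd reflection turns Dirichlet eigenfunctions of $\Omega$ into eigenfunctions of the Friedrichs Laplacian on $X_\Omega$, so Theorem \ref{main} gives the following.

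\begin{theorem}
For $\Omega$ and $\gamma$ as in Theorem \ref{main}, the surface $X_\Omega$ has a sequence of normalized eigenfunctions with $\|\phi_j\|_{L^q(X_\Omega)}\gtrsim\lambda_j^{\gamma(\frac12-\frac1q)}$ for all $2<q\le\infty$.
\end{theorem}

\begin{remark}
On flat two-tori, $\|e^{it\Delta}f\|_{L^4([0,1]\times\mathbb T^2)}\lesssim\|f\|_{H^s}$ for every $s>0$ \cite{Bou,BD}. Taking $f=\phi_j$ shows that the corresponding estimate fails for $s<\frac1{68}$ on almost every L-shaped polygon, and for $s<\frac1{24}$ on a residual set.
\end{remark}

\subsection{Obtaining Concentration Estimates}\label{sec:obtain}

Write $\theta=c/a$, and call the side $S=\{c\}\times(d,b)$ the \emph{wall}. Reflecting $\Omega$ in all of its other sides produces a flat surface $M$ with boundary, made of two cylinders with coordinates $(X,Y)$,
\[
C_1=[-c,c]\times(\RR/2b\ZZ),\qquad C_2=[c,2a-c]\times(\RR/2d\ZZ).
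\]
For $|Y|<d$, the points $(c,Y)$ and $(-c,Y)$ of $C_1$ are glued to the points $(c,Y)$ and $(2a-c,Y)$ of $C_2$. The rest of $\prtl C_1$ lies over $S$. Let $G$ be the group of order four generated by $Y\mapsto-Y$ and by the map that is $X\mapsto -X$ on $C_1$ and $X\mapsto 2a-X$ on $C_2$. A function $u$ on $M$ folds to the function
\[
\mathcal Fu=\sum_{g\in G}(\det g)\,(u\circ g)\big|_\Omega .
\]
We call $u$ \emph{admissible} if it is smooth on each closed cylinder and its two pieces agree to first order along the glued segments. In that case $\mathcal Fu$ is $C^1$ and piecewise smooth in $\Omega$, and it vanishes on $\prtl\Omega\setminus \overline S$.

For integers $m,n\ge1$ put
\[
\mu=mb+nd,\qquad \beta=2(d+mb-\theta\mu),
\]
and suppose that $0<\beta<d$. A line of slope $\mu/a$ rises by $2mb+2d-\beta$ in crossing $C_1$ and by $2nd-2d+\beta$ in crossing $C_2$. Hence the lines of this slope through $\{c\}\times(d-\beta,d)$ cross $C_2$, enter $C_1$ through $\{-c\}\times(-d,-d+\beta)$, and close up. They form a channel of periodic orbits \emph{that never meets the wall}. Its length, width and area are
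\[
\ell=2(a^2+\mu^2)^{1/2},\qquad w=2a\beta/\ell,\qquad \ell w=2a\beta .
\]
Unfold the channel to the band $d-\beta<Y-\frac\mu a(X-c)<d$ in the plane. Let $s$ be the coordinate along the band, measured from the origin, and let $r$ be the signed distance from its lower edge, so that the band is $\{0<r<w\}$. For an integer $k\ge1$ the function
\begin{equation}\label{wave}
W=e^{i\kappa s}\sin(\pi r/w),\qquad \kappa=2\pi k/\ell,
\end{equation}
is invariant under translation by $V=(2a,2\mu)$. It solves $\Delta W=E_*W$ with
\[
E_*=\kappa^2+(\pi/w)^2 .
\]

Waves of the form \eqref{wave} are the ``superscars'' of Bogomolny and Schmit \cite{BS,Bog}, who predicted on physical and numerical grounds that they dominate true eigenfunctions. Quasimodes supported on such channels are constructed in \cite{FU}. A quasimode is not enough for our purpose. Cutting $W$ off inside the channel gives an error of size $w^{-2}$, so the result could be shared among $w^{-2}$ eigenfunctions, and this more than cancels the gain from the small area. The true spectral width predicted in \cite{BS} is much smaller, namely $\lambda^{-1/2}\ell^{1/2}w^{-3}$ at frequency $\lambda$. For fixed $\ell$ it drops below the mean level spacing when $w\gg\lambda^{-1/6}$, which is the origin of the exponent $\frac16$.

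The proof has three steps. First we complete $W$ to a nearly exact solution in $\Omega$, whose only defect is a small boundary value on $S$. Next we move $S$. This lowers the eigenvalues without changing the length of the channel, and it yields the predicted width, up to a factor $\ell\lambda^\veps$, for most positions of the wall. Finally we stretch $\Omega$ horizontally and show that, for most stretches, boundedly many eigenvalues lie near $E_*$.

The idea of varying a parameter in order to pass from quasimodes to eigenfunctions is due to Hassell \cite{Has}, who built on an argument of Heller, O'Connor and Zelditch. Our second step is a form of spectral averaging (cf.\ \cite{SW}) for a moving boundary. In the third step the eigenvalues do not move monotonically relative to $E_*$. We use instead that the resolvent of $-\prtl_x^2$ commutes with $\Delta$ on a subspace of codimension two.

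\section{Eigenfunction concentration on L-shaped domains}

\subsection{Reduction to a single channel}

We use $(a,b,\theta,d)$ as coordinates on the space of polygons. Fix $0<\eta<1$. Given $m,n,k$, put
\[
\veps=\eta/30,\qquad \lambda=\pi k/\mu,\qquad \Lambda=\lambda^\veps,\qquad R=\Lambda^{-8}\mu^{-1}.
\]

\begin{theorem}\label{channel}
For every compact set $\mathcal K$ of polygons there is $K=K(\eta,\mathcal K)$ with the following property. For each $b,d$ with $d/(b-d)\notin\ZZ$ there are $\beta_0,\lambda_0,C>0$ such that, if $\lambda\ge\lambda_0$ and $Q$ is a rectangle in the $(a,\theta)$-plane with sides at least $\lambda^{-1}$ on which $(a,b,\theta,d)\in\mathcal K$ and
\begin{equation}\label{hyp}
\mu\ge10a,\qquad 0<\beta\le\beta_0,\qquad \mu^{11}\beta^{-6}\le\lambda^{1-\eta},
\end{equation}
then outside a subset of $Q$ of measure at most $C\Lambda^{-1}|Q|$:
\begin{enumerate}
\item[(a)] at most $K$ eigenvalues, counted with multiplicity, lie in $[E_*-3R,E_*+3R]$;
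\item[(b)] there is a set $\omega\subset\Omega$ with $|\omega|<C\beta$ and
$\sum_{|\lambda_j^2-E_*|<3R}\|\phi_j\|^2_{L^2(\omega)}>\frac13$.
\end{enumerate}
\end{theorem}

Nearby L-shaped polygons are related by bi-Lipschitz maps close to the identity, so eigenvalues and spectral projections depend continuously on the polygon. Hence (a) and (b) are open conditions. In particular they are measurable, and by Fubini's theorem we may prove (a) by varying only $a$, and (b) by varying only $\theta$. We also record that \eqref{hyp} implies $0.98\lambda^2\le E_*\le1.01\lambda^2$ for large $\lambda$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal O(K,\gamma,N)$ be the set of polygons for which there are numbers $N^2<E'<E''$ and a set $\omega$ with $|\omega|<(E'')^{-\gamma/2}$, such that $[E',E'']$ contains at most $K$ eigenvalues and
\[
\sum_{E'<\lambda_j^2<E''}\|\phi_j\|_{L^2(\omega)}^2>\tfrac13 .
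\]
This set is open, and \eqref{conc} holds with $C=\sqrt{3K}$ for every polygon in $\bigcap_N\mathcal O(K,\gamma,N)$. It suffices to treat one $\gamma<\gamma_0$ and one compact box of parameters at a time. Choose $\eta$ with $\gamma<(1-\eta)\gamma_0$, and take $K$ from Theorem \ref{channel} for a slightly larger box.

Suppose first that $\gamma_0=\frac16$. We show that each $\mathcal O(K,\gamma,N)$ is dense in the box. Given a polygon, perturb it so that $d/(b-d)\notin\ZZ$. The numbers $\theta_{m,n}=(d+mb)/\mu$ with $\mu$ large are dense in $(0,1)$, so we may fix $m,n$ with $\mu>10a$ and $\theta_{m,n}$ as close to $\theta$ as we wish. Note that $\beta=2\mu(\theta_{m,n}-\theta)$. Let $Q$ be the product of a short fixed interval in $a$ with the interval of $\theta$ on which
\[
1\le\beta\,\mu^{-11/6}\lambda^{(1-\eta)/6}\le2 .
\]
As $k\to\infty$, Theorem \ref{channel} provides a point of $Q$ satisfying (a) and (b), with $|\omega|=o(\lambda^{-\gamma})$. For large $k$ this point lies in $\mathcal O(K,\gamma,N)$.

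Now suppose that $\gamma_0=\frac1{17}$. By Fubini's theorem we may fix $b,d$ with $d/(b-d)\notin\ZZ$. Write
\[
\beta=2\theta d\,(x_m-n),\qquad x_m=m\alpha+\frac1\theta,\qquad \alpha=\frac{(1-\theta)b}{\theta d}.
\]
Let $\Theta_m$ be the set of $\theta$ for which the fractional part $\{x_m\}$ lies in $[1/m,12/m]$. Since $|\prtl_\theta x_m|\approx m$, the box meets $O(m)$ components of $\Theta_m$, each an interval of length $\approx m^{-2}$. On such an interval take $n=\lfloor x_m\rfloor$, so that $\mu\approx m$ and $\beta\approx1/m$. Choose $k$ so that \eqref{hyp} holds and $\lambda\approx m^{17/(1-\eta)}$. By Theorem \ref{channel}, the set of $(a,\theta)$ in the box with $\theta\in\Theta_m$ for which (a) or (b) fails has measure $O(m^{-1-17\veps})$. By the Borel--Cantelli lemma, almost every $(a,\theta)$ lies in only finitely many of these sets. When (b) holds we have $|\omega|\lesssim1/m=o(\lambda^{-\gamma})$.

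It remains to see that $\theta\in\Theta_m$ for infinitely many $m$ whenever $\alpha$ is irrational. This is a classical argument. Let $p/q$ be a convergent of $\alpha$ with $q>6$. As $m$ runs through $[q,2q)$, the product $mp$ runs through all residues modulo $q$. So we can choose such an $m$ with $\{mp/q+1/\theta\}\in[3/q,4/q)$. Since $|m\alpha-mp/q|<2/q$, we get $\{x_m\}\in(1/q,6/q)\subset[1/m,12/m]$.
\end{proof}

The rest of the paper proves Theorem \ref{channel}. We take $\beta_0$ small and $\lambda$ large. Implicit constants may depend on $\eta$, $\mathcal K$, $b$ and $d$, except that in Section \ref{sec:count} they depend only on $\eta$ and $\mathcal K$. Define the lengths
\[
h=\Lambda(\mu/\lambda)^{1/2},\qquad \sigma=\Lambda^{-2}\lambda^{-1}.
\]
From \eqref{hyp} we have $\ell\approx\mu$, $w\approx\beta/\mu$, $1\lesssim\mu\lesssim\lambda^{1/11}$ and $w^{-1}\lesssim\lambda^{1/6}$. Moreover,
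\begin{equation}\label{key}
\frac{(h/w)^3}{\sigma R}\approx\Lambda^{13}\lambda^{-1/2}\mu^{11/2}\beta^{-3}\le\Lambda^{-2}.
\end{equation}
In particular $\sigma\ll h\ll w$.

\subsection{Treatment of the channel wave}\label{sec:wave}

Here and in Section \ref{sec:wall} we fix $a$ and let $c$ range over an interval $J$ of length at most $\sigma$ on which \eqref{hyp} holds. We write $\Omega_c$ for the polygon and $\Delta_c$ for its Laplacian. We freeze $\beta$, $w$, $E_*$, $W$ and the coordinates $(s,r)$ at their values for one point of $J$. For the other $c\in J$, the true edges of the channel move by $O(\sigma)$, and the true value of $E_*$ changes by $O(\sigma w^{-3})=O(\lambda^{-1/2})$, which is less than $R$.

\begin{lemma}\label{lem:wave}
For $c\in J$ there are functions $\psi_c$ on $\Omega_c$ and $f_c\in L^2(d,b)$ such that $\|\psi_c\|^2\approx\beta$, $|\supp\psi_c|\lesssim\beta$, and
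\begin{gather}
\|f_c\|^2+\lambda^{-2}\|\prtl_cf_c\|^2\lesssim(h/w)^3\beta,\label{fbound}\\
\|\mathbf 1_{|\Delta_c-E_*|\ge\lambda}\,\psi_c\|^2\lesssim(h/w)^3\beta.\label{far}
\end{gather}
If $\phi$ is a normalized eigenfunction of $\Delta_c$ with eigenvalue $E$, then
\begin{equation}\label{green}
(E-E_*)\langle\phi,\psi_c\rangle=-\int_d^b\prtl_x\phi(c,y)\,\overline{f_c(y)}\,dy+O(\lambda^{-100}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a smooth cutoff with $|\chi^{(j)}|\lesssim_j h^{-j}$, whose derivative is supported within $2h$ of $\{0,w\}$. With $\mathcal D=\prtl_s^2+\prtl_r^2+(\pi/w)^2$, define a function on the plane by
\[
U_\chi=e^{i\kappa s}\sum_{j=0}^N\mathcal A_j,\qquad \mathcal A_0=\chi(r)\sin\frac{\pi r}w,\qquad \mathcal A_{j+1}=\frac i{2\kappa}\int_0^s\mathcal D\mathcal A_j\,ds' .
\]
For $j\ge1$, the function $\mathcal A_j$ vanishes for $r\notin\supp\chi'$, and its value at $(s,r)$ depends only on the germ of $\chi$ at $r$. On $\supp \chi'$ the sine is $O(h/w)$, and $\mu/(\kappa h^2)\approx\Lambda^{-2}$. So induction gives
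\[
|\prtl^\alpha\mathcal A_j|\lesssim(h/w)\Lambda^{-2j}h^{-|\alpha|}\qquad\text{for } j\ge1,\ |s|\lesssim\mu .
\]
Hence $(\Delta-E_*)U_\chi=-e^{i\kappa s}\mathcal D\mathcal A_N=O(\lambda^{-100})$ in this region, if $N=N(\veps)$ is large.

We use three cutoffs. The first, $\chi_0$, equals $1$ on $[-h,w+h]$ and is supported in $[-2h,w+2h]$. The second, $\chi_+$, is supported in $[w-2h,w+2h]$ and equals $\chi_0$ for $r\ge w-h$. The third, $\chi_-$, is supported in $[-2h,2h]$ and equals $\chi_0$ for $r\le h$. Denote the corresponding functions by $U$, $U_+$ and $U_-$. Then $U=W$ for $-h\le r\le w+h$. Since $W$ is invariant under $V$, the function
\[
U'=U\ \text{ for } r\le w/2,\qquad U'=U(\cdot+V)\ \text{ for } r\ge w/2
\]
is also a smooth approximate solution. It equals $U$ for $r\le w+h$ and equals $U(\cdot+V)$ for $r\ge-h$.

As a first approximation, take
\[
u_0=\sum_{j\in\ZZ}U'(X,Y+2jb)\ \text{ on }C_1,\qquad u_0=\sum_{j\in\ZZ}U(X,Y+2jd)\ \text{ on }C_2 .
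\]
A distance $h$ in $r$ corresponds to a distance $\approx h\mu\ll\beta$ in $Y$. Thus, for fixed $X$, the supports of $U$ and $U'$ lie in an interval of length $2\beta$. We compare the two pieces of $u_0$ near the glued segments, where $|Y|<d$.

Near $X=c$, the piece on $C_1$ is $U'(X,Y)=U(X,Y)$. The piece on $C_2$ exceeds it by
\[
U(X,Y+2d)=U_+(X,Y+2d).
\]
Near $X=-c$, the piece on $C_1$ is $U'(X,Y-2mb)=U(X+2a,Y+2nd)$. The piece on $C_2$ exceeds it by
\[
U(X+2a,Y+2nd-2d)=U_-(X+2a,Y+2nd-2d).
\]

To remove the first discrepancy we add to $C_1$ the periodization of the narrow beam $U_+(X,Y+2d)$. Its central line arrives at $(c,-d)$, and we follow this line backwards in $M$. Put
\[
y_j=-d+2j(b-d),\qquad j_0=\lceil d/(b-d)\rceil .
\]
We use the displacements computed in Section \ref{sec:obtain}. A line arriving at $(c,y_j)$ in $C_1$ started from $(-c,y_{j+1}+\beta)$. If $|y_{j+1}+\beta|<d$, then before that it crossed $C_2$, starting from $(c,y_{j+1})$. Since $d/(b-d)\notin\ZZ$, we have $|y_j|<d$ for $1\le j<j_0$, and $d<y_{j_0}<2b-d$. For small $\beta_0$, the line therefore crosses the glued segments at a distance $\gtrsim1$ from their endpoints, and it reaches $\prtl M$ after length $O(\mu)$. These positions change only by $O(\sigma\mu)$ as $c$ varies in $J$. We continue the beam along the line until it reaches $\prtl M$, using in each cylinder the translate of $U_+$ that extends it. This creates no new discrepancy.

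The second discrepancy is removed in the same way by a translate of $U_-$. Its central line leaves $(-c,d)$, and it is the image of the previous line under $(X,Y)\mapsto(-X,-Y)$.

Let $u$ be the sum of $u_0$ and the two beams. Then $u$ is admissible and $(\Delta-E_*)u=O(\lambda^{-100})$. On each cylinder it is the restriction of a function that does not depend on $c$, because all translations used lie in $2a\ZZ\times(2b\ZZ+2d\ZZ)$. Set
\[
\psi_c=\mathcal Fu,\qquad f_c(y)=\psi_c(c,y)\quad\text{for } d<y<b .
\]
The support of $\psi_c$ has area $O(\mu w)=O(\beta)$. Near the reentrant corner an eigenfunction and its gradient are $O(\mathrm{dist}^{2/3})$ and $O(\mathrm{dist}^{-1/3})$, so Green's formula applies and gives \eqref{green}. Only the narrow beams and the $O(h)$-neighborhoods of the edges of the channel meet $\prtl M$. Hence $|f_c|+\lambda^{-1}|\prtl_cf_c|\lesssim h/w$, with support in a set of length $O(h\mu)$. Since $(h/w)^2h\mu\approx(h/w)^3\beta$, this is \eqref{fbound}.

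Finally, let $\chi_1$ equal $1$ on $[2h,w-2h]$ and be supported in $[h,w-h]$. Then $u_1=\chi_1W$ defines a smooth function, compactly supported in the interior of $M$, and $\mathcal Fu_1\in\dom\Delta_c$. Both $u-u_1$ and $h^2(\Delta-E_*)u_1$ are $O(h/w)$ and are supported in a set of area $O(h\mu)$. As $h^{-2}\lesssim\lambda$, the spectral theorem gives \eqref{far}. Next,
\[
\|\mathcal Fu_1\|^2=\sum_{g\in G}(\det g)\langle u_1,u_1\circ g\rangle .
\]
The term $g=1$ is $(\frac12+o(1))\ell w$. For $g\ne1$ the wave vectors of $u_1$ and $u_1\circ g$ differ by $\gtrsim\lambda/\mu$, while the amplitudes have gradient $O(1/w)$. One integration by parts bounds these terms by $O(\ell w\cdot\mu/(\lambda w))=o(\ell w)$. Thus $\|\psi_c\|^2\approx\beta$.
\end{proof}

\subsection{The contribution of distant eigenvalues}\label{sec:wall}

For a real eigenfunction $\phi$ of $\Delta_c$ we call $g=\prtl_x\phi(c,\cdot)\in L^2(d,b)$ its \emph{wall data}. We begin with a conservation law.

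Let $u$ and $v$ be real eigenfunctions with the same eigenvalue $E$, on polygons $\Omega_c$ and $\Omega_{c'}$, with wall data $g$ and $g'$. Translate both polygons so that their walls lie on $x=0$. The integral over a vertical chord
\[
\mathcal M(x)=\int(\prtl_xu\,\prtl_xv-\prtl_yu\,\prtl_yv+Euv)\,dy
\]
takes a constant value $\mathcal M_-$ for $x<0$ and a constant value $\mathcal M_+$ for $x>0$. The integrand is $O(|y-d|^{-2/3})$, so we may let $x\to0$ from both sides. This gives
\begin{equation}\label{momentum}
\mathcal M_--\mathcal M_+=\langle g,g'\rangle .
\end{equation}

Pull $\Omega_c$ back to a fixed polygon by a map $x\mapsto x+(c-c_0)\chi(x)$, where $\chi=1$ near $c_0$ and $\chi=0$ near $0$ and $a$. The resulting forms are analytic in $c$. By Rellich's theorem \cite[Ch.~VII]{Kat}, there are real analytic eigenvalue branches $E_j(c)$ with an analytic orthonormal basis of real eigenfunctions $\phi_j(c)$. Suppose that $E_j(c_0)=E_{j'}(c_0)$. Differentiating the weak eigenvalue equation gives $E_j'(c_0)\delta_{jj'}=-\int\chi'(x)\mathcal M(x)\,dx$, where $\mathcal M$ is formed from $\phi_j$ and $\phi_{j'}$. By \eqref{momentum} we obtain Hadamard's formula
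\begin{equation}\label{hadamard}
\langle g_j,g_{j'}\rangle=-E_j'(c)\,\delta_{jj'}\qquad\text{whenever }E_j(c)=E_{j'}(c).
\end{equation}

The main point is that this orthogonality nearly persists for different positions of the wall.

\begin{lemma}\label{lem:bessel}
Let $E\in[\lambda^2/2,2\lambda^2]$. Consider the pairs $(j,c)$ with $c\in J$, $E_j(c)=E$ and $\|g_j(c)\|\ge\lambda^{-10}$. Enumerate the corresponding wall positions as $c_i$ and the wall data as $g_i$, and put $\hat g_i=g_i/\|g_i\|$. Then
\[
\sum_i|\langle\hat g_i,f\rangle|^2\le2\|f\|^2\qquad\text{for all } f\in L^2(d,b).
\]
\end{lemma}

The branches are analytic and nonincreasing, so each contributes at most one pair. By Weyl's law there are $O(\lambda^2)$ pairs.

Given the lemma, we prove part (b) of Theorem \ref{channel}. We claim that
\begin{equation}\label{outside}
\int_J\|\mathbf 1_{|\Delta_c-E_*|>R}\,\psi_c\|^2\,dc\lesssim\Lambda^{-2}\sigma\beta .
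\end{equation}
By \eqref{far} and \eqref{key} we need only consider eigenvalues with $R<|E_j-E_*|<\lambda$. For these we use \eqref{green}. Its error term is negligible, and so are the terms with $\|g_j\|<\lambda^{-10}$. In the remaining terms we change variables from $c$ to $E=E_j(c)$ using \eqref{hadamard}. We are left with
\[
\int_{R<|E-E_*|<\lambda}\ \sum_i|\langle\hat g_i,f_{c_i}\rangle|^2\,\frac{dE}{(E-E_*)^2}.
\]
Write $f_{c_i}=f_{c_0}+\int_{c_0}^{c_i}\prtl_cf_c\,dc$ with $c_0\in J$ fixed. By Lemma \ref{lem:bessel}, Minkowski's inequality and \eqref{fbound}, the sum over $i$ is at most
\[
2\Big(\|f_{c_0}\|+\int_J\|\prtl_cf_c\|\,dc\Big)^2\lesssim(h/w)^3\beta .
\]
The integral is thus $O(R^{-1}(h/w)^3\beta)$, and \eqref{outside} follows from \eqref{key}.

By Chebyshev's inequality, for all $c\in J$ outside a set of measure $O(\Lambda^{-2}\sigma)$, at least half of the mass of $\psi_c$ lies in the window $|E-E_*|\le R$. For such $c$, with $\omega=\supp\psi_c$,
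\[
\sum_{|E_j-E_*|\le R}\|\phi_j\|^2_{L^2(\omega)}\ge\sum_{|E_j-E_*|\le R}\frac{|\langle\phi_j,\psi_c\rangle|^2}{\|\psi_c\|^2}\ge\frac12 .
\]
The frozen value of $E_*$ is within $R$ of the true one, and the frozen value of $\beta$ is comparable to the true one, so (b) holds. Covering the range of $c$ by intervals $J$ of length $\sigma$ proves the assertion about (b).

\begin{proof}[Proof of Lemma \ref{lem:bessel}]
We must show that the Gram matrix $\Gamma=(\langle\hat g_i,\hat g_{i'}\rangle)$ has norm at most $2$. By \eqref{hadamard}, its off-diagonal entries with $c_i=c_{i'}$ vanish. So let $u$ and $v$ be the eigenfunctions for two indices with $\tau=c_{i'}-c_i\neq0$, translated as above. Put $\rho=(\Lambda\lambda)^{-1}$, and let $[u]$ denote the supremum of $|u|$ within distance $2\rho$ of the reentrant corner. We shall prove that
\begin{gather}
|\langle g_i,g_{i'}\rangle|\lesssim\Lambda^{-1}\rho^{-1}[u]\,[v]+\lambda^{-100},\label{offdiag}\\
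\rho^{-1/2}[u]\lesssim\|Pg_i\|+\lambda^{-100},\label{corner}
\end{gather}
where $P$ is an orthogonal projection on $L^2(d,b)$ that has rank $O(1)$ and does not depend on $i$. These bounds give
\[
\|\Gamma-I\|_{HS}\lesssim\Lambda^{-1}\sum_i\|P\hat g_i\|^2+\lambda^{-50}\lesssim\Lambda^{-1}\|\Gamma\|+\lambda^{-50},
\]
and hence $\|\Gamma\|\le2$ for large $\lambda$.

To prove \eqref{offdiag}, expand in the functions $e_j(y)=\sqrt{2/b}\,\sin(\pi jy/b)$ for $x<0$. With $\zeta_j^2=E-(\pi j/b)^2$,
\[
u=\sum_j\alpha_j\frac{\sin\zeta_j(x+c_i)}{\zeta_j}\,e_j(y),\qquad
v=\sum_j\alpha_j'\frac{\sin\zeta_j(x+c_i+\tau)}{\zeta_j}\,e_j(y).
\]
For $x>0$ there are expansions of the same form, with $b$ replaced by $d$ and $c_i$ by $c_i-a$. We mark their coefficients with a tilde. For an even function $\Psi$, write
\[
\Sigma(\Psi)=\sum_j\alpha_j\alpha_j'\Psi(\zeta_j)-\sum_j\tilde\alpha_j\tilde\alpha_j'\Psi(\tilde\zeta_j).
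\]
Then \eqref{momentum} says that $\langle g_i,g_{i'}\rangle=\Sigma(\cos\zeta\tau)$.

Next put $v_l=(-\prtl_x^2)^lv=(E+\prtl_y^2)^lv$. The quantity $\Sigma(\zeta^{2l-1}\sin\zeta\tau)$ is the difference of the values of $\int(v_l\prtl_xu-u\prtl_xv_l)\,dy$ for $x<0$ and for $x>0$. The function $v_l$ solves the eigenvalue equation, and it vanishes on the horizontal sides and on the wall. So Green's formula turns this difference into an integral of $v_l\prtl_\nu u-u\prtl_\nu v_l$ over an arc centered at the corner. For $l=0$ we shrink the arc and get zero. For $l\ge1$ we use the arc of radius $\rho$, with interior estimates after odd reflection. This gives
\[
\Sigma(\zeta^{-1}\sin\zeta\tau)=0,\qquad |\Sigma(\zeta^{2l-1}\sin\zeta\tau)|\lesssim_l\rho^{-2l}[u]\,[v].
\]

Let $z\cot z=\sum p_lz^{2l}$ near $z=0$. For all complex $z$,
\[
\cos z=\sum_{l=0}^Np_lz^{2l-1}\sin z+O\big(|z|^{2N+2}e^{|\operatorname{Im}z|}\big).
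\]
We insert $z=\zeta\tau$ and apply $\Sigma$. By the normalization of $u$, the sum of $|\alpha_j|^2$ over real $\zeta_j$ is $O(\lambda^2)$, while for imaginary $\zeta_j$ the coefficient $\alpha_j$ decays exponentially in $|\zeta_j|$. The same holds for the other three families of coefficients. Since $\lambda|\tau|\le\Lambda^{-2}$, the remainder contributes $O(\lambda^{-100})$ when $N$ is large. The main terms contribute
\[
O\Big(\sum_{l=1}^N|\tau|^{2l-1}\rho^{-2l}[u]\,[v]\Big).
\]
As $|\tau|/\rho\le\Lambda^{-1}$, this proves \eqref{offdiag}.

To prove \eqref{corner}, take polar coordinates $(\varrho,\vartheta)$ at the corner, with $\vartheta=0$ on the wall. Then
\[
u=\sum_{j\ge1}u_j\Phi_j(\varrho)\sin\frac{2j\vartheta}3,\qquad
g_i(d+\varrho)=\pm\sum_{j\ge1}\frac{2j}3u_j\frac{\Phi_j(\varrho)}\varrho .
\]
Here $\Phi_j$ is the multiple of the Bessel function $J_{2j/3}(\sqrt E\varrho)$ that satisfies
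\[
1-E\varrho^2/4\le(\rho/\varrho)^{2j/3}\,\Phi_j(\varrho)\le1\qquad\text{for }\sqrt E\varrho\le1 .
\]
The $L^2$ bound for $u$ on $\sqrt E\varrho\le1$ gives $|u_j|\lesssim\lambda j^{1/2}(2/\Lambda)^{2j/3}$. So, for $N$ large, the terms with $j>N$ contribute $O(\lambda^{-200})$ both to $[u]$ and to the norm of $g_i$ in $L^2(d,d+\rho)$.

Let $P$ be the projection onto the span of the functions $\mathbf 1_{\varrho<\rho}\Phi_j(\varrho)/\varrho$ with $j\le N$. In the variable $t=\varrho/\rho$, the functions $\Phi_j/t$ converge in $L^2(0,1)$, as $\lambda\to\infty$, to the linearly independent functions $t^{2j/3-1}$. Hence
\[
\sum_{j\le N}|u_j|\lesssim\rho^{1/2}\big(\|Pg_i\|+\lambda^{-200}\big),
\]
and \eqref{corner} follows.
\end{proof}

\subsection{The number of nearby eigenvalues}\label{sec:count}

It remains to prove part (a). Fix $\theta$ and $a_0$, and let $a=a_0t^{-1/2}$ with
\[
t\in I=[1,1+\Lambda^{-4}\lambda^{-1}].
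\]
After rescaling $x$, the Laplacian becomes the operator $H_t$ of the form
\[
q_t(u,v)=t\langle\prtl_xu,\prtl_xv\rangle+\langle\prtl_yu,\prtl_yv\rangle,\qquad u,v\in H^1_0(\Omega),
\]
on the fixed polygon $\Omega=\Omega(a_0,b,c,d)$, where $c=\theta a_0$. The numbers $\mu$ and $\beta$ do not depend on $t$, and
\[
E_*(t)=\frac{\pi^2k^2t}{a_0^2+t\mu^2}+\frac{\pi^2}{\beta^2}\Big(1+\frac{t\mu^2}{a_0^2}\Big).
\]
Put $\xi^2=E_*'(1)$. Then $\xi\approx\lambda/\mu$ and $1\le\xi^2\le\lambda^2/50$. Also $|E_*''|\lesssim\lambda^2/\mu^2$, so $E_*(t)$ is within $O(R)$ of its tangent line at $t=1$ throughout $I$. Define
\[
L_t=H_t-E_*(1)-(t-1)\xi^2 .
\]
Let $\mathcal W_t$ be the spectral subspace on which $|L_t|\le R'$, where $R'\approx R$ is large enough that $\mathcal W_t$ contains all the eigenfunctions counted in (a). Covering the range of $a$ by intervals of this type, we see that (a) follows from the next lemma.

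\begin{lemma}\label{lem:count}
There is $K=K(\eta,\mathcal K)$ such that $|\{t\in I:\dim\mathcal W_t>K\}|\lesssim\Lambda^{-1}|I|$.
\end{lemma}

Split $\Omega$ into the rectangles $\Omega_-=(0,a_0)\times(0,d)$ and $\Omega_+=(0,c)\times(d,b)$. Let $A$ be the self-adjoint operator $-\prtl_x^2$ with Dirichlet conditions on each horizontal chord. On each rectangle it is diagonalized by the sine expansion in $x$, with eigenvalues $\xi_j^2$, where the $\xi_j$ form an arithmetic progression. Put $T=A-\xi^2$. If $u\in\dom A\cap\dom H_t$, then $u$ lies in the domain of every $H_{t'}$, and
\begin{equation}\label{pencil}
L_tu-L_{t'}u=(t-t')Tu .
\end{equation}
The proof of Lemma \ref{lem:count} uses two facts about $A$.

\begin{lemma}\label{lem:commute}
For $z\notin\RR$ there is a subspace of $\dom H_t$ of codimension at most two, on which $(A-z)^{-1}u\in\dom H_t$ and $H_t(A-z)^{-1}u=(A-z)^{-1}H_tu$.
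\end{lemma}

\begin{proof}
Write $\mathcal R_z=(A-z)^{-1}$ and let $u,v\in H^1_0(\Omega)$. The sine expansions show that $\mathcal R_zu$ is in $H^1$ on each rectangle and vanishes on all sides other than $y=d$. They also show that $q_t(\mathcal R_zu,v)=q_t(u,\mathcal R_{\bar z}v)$ when the forms are summed over the two rectangles.

The traces $p_-$ and $p_+$ of $\mathcal R_zu$ on $y=d$, from below and from above, solve $-p''-zp=u(\cdot,d)$ with Dirichlet conditions on $(0,a_0)$ and on $(0,c)$ respectively. Let $\mathcal V_z\subset H^1_0(\Omega)$ be defined by the single linear condition $p_-(c)=0$. Since $u(\cdot,d)=0$ on $(c,a_0)$ and $z\notin\RR$, this condition forces $p_-=0$ on $(c,a_0)$ and $p_-=p_+$ on $(0,c)$. Thus $\mathcal R_z\mathcal V_z\subset H^1_0(\Omega)$.

For $u\in\mathcal V_z\cap\dom H_t$ and $v\in\mathcal V_{\bar z}$ it follows that
\[
q_t(\mathcal R_zu,v)=\langle H_tu,\mathcal R_{\bar z}v\rangle=\langle\mathcal R_zH_tu,v\rangle .
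\]
Since $\mathcal V_{\bar z}$ has codimension at most one, one more linear condition on $u$ makes the two outer terms equal for all $v\in H^1_0(\Omega)$.
\end{proof}

\begin{lemma}\label{lem:sector}
Let $\Pi_t$ be the spectral projection of $H_t$ onto $[E_*(1)-\lambda,E_*(1)+\lambda]$. For $t\in I$ and $\nu\ge\xi$,
\[
\|\nu(T+2i\nu)^{-1}\Pi_t\|_{HS}^2\lesssim\nu/\xi .
\]
\end{lemma}

\begin{proof}
Dirichlet--Neumann bracketing on $\Omega_\pm$ gives Weyl's law with remainder $O(\lambda)$, so $\Pi_t$ has rank $O(\lambda)$. On the modes with $\xi_j>\lambda/2$ we have $T\ge\lambda^2/5$. Their contribution is therefore $O(\lambda\min(1,\nu^2/\lambda^4))=O(\nu/\lambda)$.

Now let $\xi_j\le\lambda/2$, and let $u_j(y)$ be the corresponding sine coefficient, on one of the rectangles, of a unit vector $u$ in the range of $\Pi_t$. Then
\[
\|u_j''+(E_*(1)-t\xi_j^2)u_j\|_{L^2}\le\lambda,\qquad \|u_j\|_{L^2}\le1,\qquad E_*(1)-t\xi_j^2\approx\lambda^2 .
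\]
Variation of constants gives $|u_j(y)|\lesssim1$. By duality, the sum of $|u_j(y)|^2$ over an orthonormal basis of the range of $\Pi_t$ is $O(1)$. Since $|\xi_j^2-\xi^2|\ge\xi|\xi_j-\xi|$, these modes contribute
\[
O\Big(\sum_j\frac{\nu^2}{\xi^2(\xi_j-\xi)^2+\nu^2}\Big)=O(\nu/\xi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Let $\nu_j=\xi\Lambda^j$, and let $j_1$ be the least integer with $\nu_{j_1}\ge\Lambda\lambda^2$. Then $j_1\lesssim1$ and $\nu_{j_1}\le\Lambda^2\lambda^2$.

The space $\mathcal W_t$ lies in the range of $\Pi_t$. By Lemma \ref{lem:sector} with $\nu=\xi$, the compression of $\mathbf 1_{|T|\le\xi}$ to $\mathcal W_t$ has trace $O(1)$. It is therefore at most $\frac14$ on a subspace of codimension $O(1)$. So we can fix $K$ such that, whenever $\dim\mathcal W_t>K$, there is a unit vector $u_t\in\mathcal W_t$ with two properties:
\begin{itemize}
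\item $\|\mathbf 1_{|T|\le\xi}\,u_t\|^2\le\frac14$;
\item the conclusion of Lemma \ref{lem:commute} holds for $u_t$ with $z=\xi^2\pm i\nu_j$ and with $z=\xi^2-2i\nu_j$, for all $1\le j\le j_1$.
\end{itemize}
Since $\|\prtl_xu_t\|^2\lesssim\lambda^2$, we also have $\|\mathbf 1_{|T|>\nu_{j_1}}u_t\|^2\lesssim\Lambda^{-1}$. Hence for some $j$,
\begin{equation}\label{dyadic}
\|\mathbf 1_{\nu_j/\Lambda<|T|\le\nu_j}\,u_t\|^2\ge\frac1{2j_1}.
\end{equation}
It suffices to fix $j$ and to bound the outer measure of the set $B$ of those $t$ for which \eqref{dyadic} holds.

Write $\nu=\nu_j$ and
\[
F_0=\frac\nu{T^2+\nu^2},\qquad F_1=TF_0,\qquad F_2=\frac\nu{T+2i\nu}.
\]
By partial fractions, each of $F_0$, $F_1$ and $F_2F_1$ maps $u_t$ into $\dom A\cap\dom H_t$ and commutes with $L_t$ on $u_t$. For $t,t'\in B$, the identity \eqref{pencil} therefore gives
\begin{align*}
(t-t')\langle F_1u_t,F_1u_{t'}\rangle&=\langle(L_t-L_{t'})F_1u_t,F_0u_{t'}\rangle\\
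&=\langle F_1L_tu_t,F_0u_{t'}\rangle-\langle F_1u_t,F_0L_{t'}u_{t'}\rangle .
\end{align*}
As $\|F_0\|\le1/\nu$ and $\|F_1\|\le\frac12$, the right side has modulus at most $R'/\nu$.

Let $t_1<\dots<t_N$ be a maximal $R'/\nu$-separated subset of $B$. Then $|B|\le2NR'/\nu$ and $N\le\lambda^{O(1)}$. The Gram matrix of the vectors $F_1u_{t_i}$ has diagonal entries at most $1$ and off-diagonal entries at most $|i-i'|^{-1}$. Its norm is thus $O(\log\lambda)$.

Put $v_i=F_2F_1u_{t_i}$. By \eqref{dyadic} we have $\|v_i\|\gtrsim\Lambda^{-1}$. By \eqref{pencil},
\[
\|L_1v_i\|\le\|L_{t_i}v_i\|+|I|\,\|Tv_i\|\le R'+|I|\nu\lesssim\Lambda^{-2}\lambda .
\]
Hence $\|(1-\Pi_1)v_i\|\lesssim\Lambda^{-2}$, and so $\|\Pi_1v_i\|\gtrsim\Lambda^{-1}$. The bound on the Gram matrix and Lemma \ref{lem:sector} now give
\[
N\Lambda^{-2}\lesssim\sum_i\|\Pi_1F_2F_1u_{t_i}\|^2\lesssim\|\Pi_1F_2\|_{HS}^2\log\lambda\lesssim\frac\nu\xi\log\lambda .
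\]
We conclude that
\[
|B|\lesssim\frac{\Lambda^2R\log\lambda}\xi\approx\Lambda^{-6}\lambda^{-1}\log\lambda\lesssim\Lambda^{-1}|I|.
\]
This proves Lemma \ref{lem:count} and completes the proof of Theorem \ref{channel}.
\end{proof}

\end{document}
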